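# Groups Quasi-isometric to $N\rtimes\mathbf R$

Claude

*Autonomous unpublished manuscript*

## Introduction

A homogeneous Riemannian manifold need not have a compact quotient. Whether it can nevertheless resemble a finitely generated group, and what that group can be, is one of the basic questions of Gromov's program. Rieffel [25] and Kapovich–Leeb [17] answered it for $\mathbf H^2\times\mathbf R$, which is a solvable Lie group $\mathbf R^2\rtimes\mathbf R$. This paper answers it for every extension of a nilpotent Lie group by a one-parameter group.

**Theorem.** *Let $N$ be a simply connected nilpotent Lie group, let $S=N\rtimes\mathbf R$ be any semidirect product, and let $\Gamma$ be a finitely generated group quasi-isometric to $S$. If $S$ is not unimodular, there is an exact sequence*
$$1\to\Delta\to\Gamma\to G\to 1,$$
*where $\Delta$ is finitely generated and virtually nilpotent and $G$ is a cocompact lattice in the isometry group of a negatively curved symmetric space. If $S$ is unimodular, $\Gamma$ is virtually polycyclic.*

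The symmetric space can be read off from $S$. Orient $\mathbf R$ so that it expands volume in $N$, and let $F$ be the normal subgroup generated by the directions in $N$ that are not exponentially expanded. We show that $S/F$ must be the Iwasawa group of the symmetric space, that $\mathbf R$ must preserve volume in $F$, and that $\Delta$ is quasi-isometric to $F$. When either of the first two conditions fails, no finitely generated group is quasi-isometric to $S$.

Up to quasi-isometry, the groups $N\rtimes\mathbf R$ include all semidirect products of a nilpotent group with a simple group of real rank one. They also include all noncompact homogeneous manifolds of dimension at most four, except for the quasi-isometry class of $\mathbf H^2\times\mathbf H^2$, which is treated in [18].

The unimodular case of the Theorem follows from the bounded height theorem in OpenAI's recent proof that virtual polycyclicity is a quasi-isometry invariant [22]. Our contribution is the non-unimodular case, whose proof does not use [22]. Several parts of it were known.

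- Kleiner and Leeb [18] treated the product of a symmetric space with a nilpotent group.
- For negatively curved $S$, the result follows from work of Tukia [27], Gabai [13], Casson–Jungreis [5], Carrasco Piaggio [4], Dymarz–Fisher–Xie [10] and Cowling–Ottazzi [7].
- Eskin, Fisher and Whyte [11] asked which Lie groups are quasi-isometric to finitely generated groups, and proved that the non-unimodular groups $\mathrm{Sol}(m,n)$ are not.
- Ferragut [12] extended their analysis of quasi-isometries to non-unimodular groups $(N_+\times N_-)\rtimes\mathbf R$, and Deng and Ni [8] showed that these are not quasi-isometric to finitely generated groups either.

In the last two items the expanded and contracted directions commute, and the key fact is that quasi-isometries preserve height. In general this is false. The Heisenberg group with weights $2,-1,1$ gives a cocompact subgroup of $\mathbf R^2\rtimes SL(2,\mathbf R)$, and most elements of the larger group fold vertical lines in two. We have to allow such folds, and to recover the symmetric space from them. We do not treat solvable groups whose weights span more than a line.

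The main work is in Sections 3 and 4. Section 1 fixes notation. Section 2 measures the rate at which a quasi-isometry changes height along vertical lines, and Section 3 shows that this rate is at most one when weights of both signs occur. Section 4 deduces that quasi-isometries preserve, up to sublinear error, the cosets of the normal subgroup generated by the contracted directions. Section 5 constructs a quasiaction of $\Gamma$ on $S/F$. Section 6 turns it into a discrete isometric action, and Section 7 identifies the kernel.

The idea of Section 3 is that a crude bound is enough. If the rate is bounded by a constant depending only on $S$, then it is at most one, since rates multiply under composition. For typical vertical lines the crude bound comes from the area of a loop. We pass from typical lines to all lines one dimension at a time, losing a constant factor at each step.

The idea of Section 4 is that a vertical segment is the only shortest path between its ends, while a path that goes down and comes back up can be pushed off itself by a central element. So a vertical line is folded at most once, and the position of the fold is tightly constrained.

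Several tools are borrowed. Invariant measures on spaces of quasi-isometries come from Shalom [26], and endpoint counts like those of Section 2 appear in [11] and [22]. Proposition 5.3 adapts an argument of Pansu [24]. The ideal triangle argument of Section 5 and the discreteness argument of Section 6 follow [25] and [18].

## 1. Background and Definitions

Write $S=NA$ with $A=\{a_t\}$ and $a_t\exp(X)a_{-t}=\exp(e^{tD}X)$. Removing the elliptic part of $D$ does not change the quasi-isometry type of $S$ (see [6]), so we assume that the eigenvalues of $D$ are real. We call them *weights*.

Let $U$, $N^0$ and $V$ be the subgroups of $N$ corresponding to the positive, zero and negative weights. Let $m_+$ and $-m_-$ be the traces of $D$ on $U$ and $V$. The group $S$ is unimodular exactly when $m_+=m_-$. Until Proposition 7.3 we assume $m_+>m_-$.

The *height* is $h(na_t)=t$, and the *vertical lines* are the curves $t\mapsto ga_t$. For $u\in U$ and $v\in V$, the lines $gA$ and $guA$ approach each other going up, while $gA$ and $gvA$ approach each other going down. We write $U(r)=\{u:|\log u|\le r\}$, and similarly $V(r)$. The distance from $g$ to the identity in a fixed left-invariant Riemannian metric is $|g|$. The letters $c$ and $C$ denote positive constants that depend only on $S$ and may change from line to line.

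**Definition 1.1.** A *$K$-quasi-isometry* of $S$ is a $K$-Lipschitz map $\psi:S\to S$ with $K$-dense image such that $d(\psi x,\psi y)\ge d(x,y)/K-K$.

Since $S$ is uniformly contractible and has bounded geometry, every quasi-isometry is within bounded distance of one of these, with bounds depending only on its constants.

**Definition 1.2.** Fix a faithful linear representation of $S$ in which $N$ is unipotent. The *gauge* $\|g\|$ is the logarithm of the larger of the operator norms of $g$ and $g^{-1}$.

The gauge is symmetric and subadditive. Up to multiplicative and additive constants, $\|na_t\|$ equals $|t|+\log(1+|\log n|)$. We use the following standard facts.

**Observation 1.3.**

1. Each $g\in S$ is uniquely a product of elements of $U$, $N^0A$ and $V$, in any prescribed order. The factors have gauge at most $C(\|g\|+1)$.
2. The set $\{\|g\|\le\eta\}$ has volume at most $e^{C(\eta+1)}$. A path of length $\ell$ from the identity, with heights in $[-\eta,\eta]$, ends at a point of gauge at most $C(\eta+\log(2+\ell))$.
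3. The subgroup $E$ generated by $U$ and $V$ is normal, and $Q=S/E$ is nilpotent. Up to constants, $|g|$ equals $|gE|_Q+\|g\|$ (Guivarc'h [15], Osin [23]). In particular $|g^{-j}g'g^j|=o(j)$ if $g\in N$, or if $g\in A$ and $g'\in N^0$.
4. If finitely many one-parameter subgroups generate a connected subgroup of $N$, each of its elements is a product of boundedly many of their elements, with polynomially bounded parameters.

**Estimate 1.4.** *Let $\sigma:[0,\ell]\to S$ be a $K$-Lipschitz path starting at the identity. Suppose $|h(\sigma(t))-\theta(t)|\le\eta$, where $\theta$ is nondecreasing, $\theta(0)=0$ and $\eta\ge\log(2+K\ell)$. Then there is $v\in V$ such that*
$$\sigma(t)=v\,a_{\theta(t)}\,b_t,\qquad \|v\|,\ \|b_t\|\le C\eta .$$
*The possible endpoints lie in a set whose unit neighborhood has volume at most $\exp(m_-|\theta(\ell)|+C\eta)$. For nonincreasing $\theta$ the same holds with $U$ and $m_+$ in place of $V$ and $m_-$.*

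*Proof.* Call a function with values in the Lie algebra of $N$ *controlled* if its component of each weight $\beta$ has norm at most $e^{\beta\theta(t)+C\eta}$. Brackets of controlled functions are controlled. So are integrals over $[0,t]$ of components with $\beta\ge0$, and integrals over $[t,\ell]$ of components with $\beta<0$.

Write $\sigma=na_h$. Then $\omega=n^{-1}\dot n$ is controlled. Write $n=vp$ with $v(t)\in V$ and $p(t)\in N^0U$, so that
$$v^{-1}\dot v+\dot pp^{-1}=\mathrm{Ad}(p)\,\omega .$$
Modulo a term of the lower central series, the right side depends only on $p$ modulo the preceding term. Also $\log p$ is a finite sum of iterated integrals of brackets of $\dot pp^{-1}$. By induction $\log p$ is controlled. Hence so are $v^{-1}\dot v$ and $\log(v(\ell)^{-1}v(t))$. Conjugating by $a_{\theta(t)}$ gives the first claim, with $v=v(\ell)$.

The volume bound holds because $V(e^{C\eta})$ is covered by $\exp(m_-\theta+C'\eta)$ translates of $a_\theta V(1)a_{-\theta}$. ∎

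**Observation 1.5.** *If $\sigma:\mathbf R\to S$ is Lipschitz and $h(\sigma(t))=\tau t+o(|t|)$ with $\tau\ne0$, there is $y\in N$ with $\|(ya_{\tau t})^{-1}\sigma(t)\|=o(|t|)$.*

Indeed, say $\tau>0$. The proof above applies on each half-line, with errors $o(|t|)$. It gives an element $v$ that works as $t\to\infty$ and an element $u$ that works as $t\to-\infty$. Take $y\in vN^0U\cap uN^0V$.

## 2. The drift of a quasi-isometry along vertical lines

Let $\Omega_K$ be the compact space of $K$-quasi-isometries fixing the identity $e$. The group $S$ acts on it by $(\psi\cdot g)(x)=\psi(g)^{-1}\psi(gx)$, and $h(\psi(g))$ is a cocycle for this action. All measures on $\Omega_K$ are probability measures. For an $A$-invariant measure, the *drift*
$$\tau(\psi)=\lim_{t\to\pm\infty}h(\psi(a_t))/t$$
exists almost everywhere.

Let $H\subset N$ be a connected subgroup normalized by $A$, and consider an $AH$-invariant measure. Its drift is invariant under $H\cap U$ by the forward limit, under $H\cap V$ by the backward limit, and under $H\cap N^0$ by Observation 1.3(3). So ergodic $AH$-invariant measures have constant drift.

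**Definition 2.1.** The *speed* $s_K(H)$, or simply $s(H)$, is the supremum of $|\tau|$ over ergodic $AH$-invariant measures on $\Omega_K$.

**Lemma 2.2.** *Let $\nu_T$ be measures on $\Omega_K$ such that every limit of $\frac1T\int_0^T\nu_T\cdot a_t\,dt$, as $T\to\infty$, is $H$-invariant. Then*
$$\int\max_{0\le t\le T}|h(\psi(a_t))|\,d\nu_T\le s(H)T+o(T).$$
*In particular $|h(\psi(a_t))|\le s_K(1)|t|+o(|t|)$, uniformly on $\Omega_K$.*

*Proof.* Pass to a subsequence along which the averages converge to $\mu$. This measure is $AH$-invariant. Cut $[0,T]$ into blocks of length $\ell$ and average over the position of the first block. This bounds the upper limit of the left side divided by $T$ by $\frac1\ell\int|h(\psi(a_\ell))|\,d\mu$. As $\ell\to\infty$, this tends to $\int|\tau|\,d\mu\le s(H)$. ∎

**Lemma 2.3.** *Suppose an $AU$-invariant measure has constant drift $\tau$. Then either $\tau\ge1$, or $\tau<0$ and $m_-|\tau|\ge m_+$.*

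*Proof.* For most $\psi$ and most $u\in U(1)$, the path $\psi(ua_{-t})$, $0\le t\le T$, starts near $e$ and has height $-\tau t+o(T)$. By Estimate 1.4 its endpoint lies in a set covered by $e^{m_+\tau T+o(T)}$ unit balls if $\tau\ge0$, and by $e^{m_-|\tau|T+o(T)}$ unit balls if $\tau<0$.

The preimage of a unit ball under $\psi$ has bounded diameter. It therefore contains $ua_{-T}$ only for a set of $u$ of measure $O(e^{-m_+T})$. Comparing exponents gives the claim. ∎

The next proposition allows us to ignore the directions of weight zero. It plays the part of Rieffel's theorem that quasi-isometries of $\mathbf H^2\times\mathbf R$ preserve the $\mathbf R$ direction.

**Proposition 2.4.** *For each $K$ there is $\lambda$ such that $\|\psi(g)\|\le\lambda\|g\|+o(T)$, uniformly for $\psi\in\Omega_K$ and $|g|\le T$.*

*Proof.* We first show that $h(\psi(\exp tX))=o(t)$ uniformly, for each $X$ in the Lie algebra of $N^0$. For a measure $\mu$ put $f_\mu(g)=\int h(\psi(g))\,d\mu$. This is a homomorphism on any subgroup preserving $\mu$. If the claim fails, some measure invariant under $P_0=\exp(\mathbf RX)$ has $f_\mu(\exp X)\neq0$.

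Choose a chain $P_0\lhd P_1\lhd\dots\lhd N\lhd S$. Suppose $\mu$ is $P_i$-invariant and $g\in P_{i+1}$. Then $\mu\cdot g$ is $P_i$-invariant. Also $f_{\mu\cdot g}(p)=f_\mu(p)$ for $p\in P_i$, because $|p^{-j}gp^j|=o(j)$. By amenability of $P_{i+1}$, there is a $P_{i+1}$-invariant measure with the same value on $\exp X$. So there is an ergodic $S$-invariant $\mu$ with $f_\mu(\exp X)\ne0$.

Add a multiple of $X$ to the generator of $A$ so that $f_\mu$ vanishes on the resulting one-parameter group. This changes neither $h$ nor $U,N^0,V$ nor the weights. For the new choice of $A$ the measure has drift zero, contradicting Lemma 2.3. This proves the claim. By Observation 1.3(2), it follows that $\|\psi(\exp tX)\|=o(t)$.

Now let $g=na_t$ with $|g|\le T$, and fix $\epsilon>0$. Let $X_i$ be a basis of the Lie algebra of $N^0$. The image of $n$ in $Q$ is a product of factors $\exp(rX_i)$ with $|r|\le C_\epsilon T$ and factors $a_r$ with $|r|\le\epsilon T$, the number of factors being bounded independently of $\epsilon$. Indeed, its coordinates in the $j$th layer of the lower central series of $Q$ are $O(T^j)$. For $j\ge2$ that layer is spanned by brackets involving at least one $X_i$. So the layers can be corrected one after another by commutators in which the $X_i$ carry the large exponents.

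The same product in $S$ is an element $p\in N^0$ of gauge $O(\log T)$. Then $p^{-1}n$ lies in $E$, so $|p^{-1}g|\le C\|g\|+O(\log T)$. Applying the cocycle identity to all the factors gives
$$\|\psi(g)\|\le CK(\|g\|+\epsilon T)+o(T).$$
Since $\epsilon$ is arbitrary, the proposition follows. ∎

## 3. Quasi-isometries do not stretch vertical lines

In this section both $U$ and $V$ are nontrivial. The inequality $m_+>m_-$ enters only through Proposition 2.4, so the three lemmas are symmetric in $U$ and $V$. It is essential that the constants $c$ and $C$ do not depend on $K$. The $o(T)$ terms may depend on $K$.

The first lemma says that typical lines which diverge in the domain diverge in the image at a rate proportional to the drift.

**Lemma 3.1.** *Suppose $V\subset H$, and let $\mu$ be an ergodic $AH$-invariant measure with drift $\tau\ne0$. Let $g_T$ be random elements of $H$, independent of $\psi$, with $\|g_T\|=O(T)$. Suppose their images in $N/N^0U\cong V$ have uniformly bounded densities. Then, with probability tending to one,*
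$$\|\psi(a_T)^{-1}\psi(g_Ta_T)\|\ge c|\tau|T .$$

*Proof.* Assume $\tau>0$. Otherwise exchange $U$ and $V$ in the target. Write $g_T=vp$ with $v\in V$ and $p\in N^0U$. Fix $b\geq 1$ such that $va_{-bT}$ stays within bounded distance of $a_{-bT}$.

For $g\in H$, Observation 1.5 gives, almost surely, a point $Y(g)\in S$ such that $\psi(ga_t)$ is within gauge distance $o(|t|)$ of $Y(g)a_{\tau t}$. Each $\psi\cdot g$ has law $\mu$. So with probability tending to one, this distance is $o(T)$ for all $|t|\le bT$ and for each of $g=e,v,g_T$.

The lines $A$ and $vA$ approach each other going down. Hence $Y(e)^{-1}Y(v)=\delta q$ with $\delta\in V$ and $q\in N^0A$. Comparing the lines at time $-bT$ gives $\|q\|=o(T)$. The lines $vA$ and $g_TA$ are at sublinear distance going up, so $Y(e)^{-1}Y(g_T)\in\delta N^0AU$.

Put $\delta_t=a_{-\tau t}\delta a_{\tau t}$. By Observation 1.3(1), the gauge we are estimating is at least $c\|\delta_T\|-o(T)$. If $\delta_{T/2}\notin V(1)$, then $\|\delta_T\|\ge c\tau T$ and we are done.

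Otherwise $\psi(va_{T/2})$ is within gauge distance $o(T)$ of $\psi(a_{T/2})$, so it lies in a set covered by $e^{o(T)}$ unit balls. For a given $\psi$, this confines $v$ to a set of measure $e^{-m_-T/2+o(T)}$. The probability of this case tends to zero. ∎

**Lemma 3.2.** $s_K(N)\le C$.

*Proof.* Let $\mu$ be an ergodic $S$-invariant measure with drift $\tau\neq 0$. Since $N$ is nilpotent, it satisfies a law $x^{k_1}y^{l_1}\cdots x^{k_r}y^{l_r}=e$ in which all exponents are nonzero. Substitute $x=v$ and $y=a_Tua_{-T}$, with $u\in U(1)$ and $v\in V(1)$ chosen uniformly at random. Let $g_1,\dots,g_{2r}=e$ be the partial products.

Call the segments $g_ia_t$, $0\le t\le T$, the *legs*. Cyclically consecutive legs have either their lower ends or their upper ends at bounded distance. Joining these ends gives a closed loop.

With probability tending to one, two things hold. First, $h(\psi(g_ia_t))=\tau t+o(T)$ on every leg. Second, the images of the midpoints of consecutive legs are at gauge distance at least $c|\tau|T$. The second follows from Lemma 3.1, applied to the powers of $v$ and, with time reversed, to the powers of $u$. Fix such $\psi,u,v$.

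The loop lies in the set $\{\|g\|\le CT\}$. Cone it off linearly in the coordinates $(\log n,t)$. This gives a disk that can be triangulated by at most $e^{CT}$ triangles of diameter at most one. Interpolate $h\circ\psi$ linearly on the triangles, and take a generic level near $\tau T/2$. The level set consists of disjoint circles and arcs. The arcs end on the legs, within $o(T)$ of their midpoints, and each leg contains an odd number of endpoints.

Some arc joins two consecutive legs. To see this, choose, among the arcs joining different legs, one that cuts off the fewest endpoints. A whole leg on that side would have its endpoints paired among themselves, which is impossible.

The image of this arc under $\psi$ has length at most $Ke^{CT}$, and its height varies by $O(K)$. By Observation 1.3(2), its ends are at gauge distance at most $CT+o(T)$. Hence $c|\tau|\le C$. ∎

**Lemma 3.3.** *Let $M\subset M'\subset N$ be connected normal subgroups of $S$ with $\dim M'/M=1$. Then $s_K(M)\le C\,s_K(M')$.*

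*Proof.* Put $s=s(M')$. The group $M'/M$ is central in $N/M$. It is generated by the image of $\exp(\mathbf RX)$, where $X$ has some weight $\beta$.

If $\beta=0$, then $\exp(\mathbf RX)$ normalizes $AM$ and preserves the mean drift of $AM$-invariant measures. Averaging over it gives $s(M)=s$. By symmetry we may therefore assume $\beta>0$.

Let $w=a_T\exp(rX)a_{-T}$, with $r$ uniform in $[-1,1]$. Let $\psi$ have any $M$-invariant law, and let $v\in V(1)$. Modulo $M$, multiplying $wva_t$ on the right by $\exp(r'X)$ changes $r$ by $r'e^{-\beta(T-t)}$. So Lemma 2.2 applies, with $H=M'$, to the law of $\psi\cdot wv$. Uniformly in $v$,
$$\mathbf E\max_{0\le t\le T}|h(\psi(wva_t))-h(\psi(wv))|\le sT+o(T).\tag{$*$}$$

*First step: $s(M)\le s(MV)+2s$.* Let $\mu$ be an ergodic $AM$-invariant measure with drift $\tau$, and write $f=f_\mu$. Then $f(mg)=f(m)+f(g)$ for $m\in M$. Moreover $f$ vanishes on $M\cap E$, since the powers of an element of $E$ have logarithmic length.

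The commutator of $w$ and $v$ lies in $M\cap E$. Therefore
$$f(wva_T)=f(va_T)+O(1),\qquad f(wv)=f(w)+O(1).$$
Subtract the case $v=e$ of $(*)$ from the general case. This gives
$$|f(va_T)-f(a_T)|\le 2sT+o(T).$$
Average $\mu\cdot va_t$ over $v\in V(1)$ and $t\in[0,T]$, and take a limit. The result is an $AMV$-invariant measure whose mean drift is within $2s$ of $\tau$.

*Second step: $s(MV)\le Cs$.* Let $\psi$ be distributed according to an ergodic $AMV$-invariant measure with drift $\tau\ne0$, and let $v$ be uniform in $V(1)$. Consider the path that goes down from $wa_T$ to $w$, crosses to $wv$, and goes up to $wva_T$. By $(*)$ and Observation 1.3(2),
$$\mathbf E\,\|\psi(wa_T)^{-1}\psi(wva_T)\|\le CsT+o(T).$$

The ends of the path are within bounded distance of $a_T$ and $g_Ta_T$, where $g_T=wvw^{-1}\in MV$. The image of $g_T$ in $N/N^0U$ is the translate by $w$ of the image of $v$. Since $N$ preserves measure on this space, the density is bounded. Lemma 3.1 now gives $c|\tau|\le Cs$. ∎

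**Theorem 3.4.** *If $U$ and $V$ are nontrivial, then $|h(\psi(a_t))|\le|t|+o(|t|)$, uniformly on each $\Omega_K$.*

*Proof.* Since the weights are real, there is a chain of normal subgroups of $S$ from $1$ to $N$ with one-dimensional quotients. By Lemmas 3.2 and 3.3, the number $s=\sup_Ks_K(1)$ is finite.

Suppose $\psi$ has drift $\tau\ne0$. By Observation 1.5, $\psi(a_t)=ya_{\tau t}b_t$ with $\|b_t\|=o(|t|)$ and $|b_t|=O(|t|)$. The quasi-isometry $\psi'(x)=\psi(y^{-1}\psi(x))$ satisfies
$$h(\psi'(a_t))=\tau^2t+o(|t|)$$
by Proposition 2.4. Thus $\tau^2\le s$ by Lemma 2.2. Hence $s^2\le s$, so $s\le1$. ∎

## 4. The cosets of $J$ are preserved up to sublinear error

Let $J$ be the normal closure of $V$ in $S$. The abelianization of $N$ has a positive weight, so $J$ does not contain $U$. We write $\|g\|_J$ for the gauge of the image of $g$ in $S/J$.

**Theorem 4.1.** *For each $K$ there is $\lambda$ such that $\|\psi(g)\|_J\le\lambda\|g\|_J+o(T)$, uniformly for $\psi\in\Omega_K$ and $|g|\le T$.*

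When $V$ is trivial, this is Proposition 2.4. For the rest of the section we assume $m_+>m_->0$.

Fix scales $T=T_j\to\infty$ and a nonprincipal ultrafilter. For a subgroup $H$, let ${}^*H$ be the group of sequences in $H$ of length $O(T_j)$. Let $\mathcal O\subset{}^*S$ consist of the sequences of gauge $o(T_j)$ along the ultrafilter. The rescaled gauge makes $\mathcal X={}^*S/\mathcal O$ a metric space. We keep the notation $h$ for rescaled height, and write $a_t$ for $(a_{tT_j})$.

By Proposition 2.4, a sequence of $K$-quasi-isometries moving $e$ by $O(T_j)$ induces a bilipschitz map of $\mathcal X$. These maps form a group $\mathcal G$ containing the left translations. Put $\mathcal H=\{h\circ\psi:\psi\in\mathcal G\}$. A *path* in $\mathcal X$ will always mean a rescaled limit of uniformly Lipschitz paths in $S$.

**Observation 4.2.**

1. *A segment or ray along which $h$ is monotone lies on a vertical line. A vertical segment is determined by its ends. An upward and a downward vertical ray from the same point form a vertical line.*
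2. *Any two points are joined by a finite chain of vertical segments.*
3. *For $k\in\mathcal H$ and any path $\sigma$, we have $|(k\circ\sigma)'|=|(h\circ\sigma)'|$ almost everywhere.*

*Proof.* The first claim in (1) is Estimate 1.4. For a ray, apply it on intervals whose rescaled lengths tend slowly to infinity. For the second, if $b$ and $a_{-t}ba_t$ lie in $\mathcal O$, then so do the intermediate conjugates. For the third, let the rays be $gba_t$ and $ga_{-t}$, with $b\in\mathcal O$. Write $b\in vN^0AU$ with $v\in V$, and take the line $gvA$.

For (2), the proof of Proposition 2.4 shows that ${}^*S={}^*E\,{}^*\!A\,\mathcal O$. By Observation 1.3(4), ${}^*E$ is generated by ${}^*U$ and ${}^*V$. Each element of these two groups is conjugate into $\mathcal O$ by some $a_t$.

For (3), suppose $(h\circ\sigma)'(t)=\tau$. By Estimate 1.4, $\sigma(t+\epsilon)=\sigma(t)\,b\,a_{\tau\epsilon}b'$, where $b$ and $b'$ have gauge $o(\epsilon)$. By Theorem 3.4 and Proposition 2.4, $k$ changes by at most $|\tau\epsilon|+o(\epsilon)$. The inverse map gives the opposite inequality. ∎

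In particular, each $k\in\mathcal H$ has slope $\pm1$ almost everywhere on each vertical line. Typical downward segments have slope $+1$.

**Lemma 4.3.** *Let $k\in\mathcal H$, $g\in{}^*S$ and $\ell>0$. There are subsets of $U(1)$, of relative measure tending to one, with the following property. For any sequence $u=(u_j)$ chosen from them, $k-h$ is constant on the segment $gua_{-t}$, $0\le t\le\ell$.*

*Proof.* Let $k=h\circ\psi$. Average $\psi_j\cdot g_jua_{-t}$ over $u\in U(1)$ and $t\in[0,\ell T_j]$. Every limit is $AU$-invariant. By Lemma 2.3 and Theorem 3.4, all of its ergodic components have drift $1$. So the mean decrease of $k$ along these segments is $\ell$, which is the largest possible decrease. ∎

**Lemma 4.4.** *Suppose $\alpha\in\mathcal G$ moves all points a bounded distance. Then $h\circ\alpha=h$. If $x$ and $\alpha x$ are the lower ends of vertical segments with a common upper end, then $\alpha x=x$.*

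*Proof.* Let $x=g\mathcal O$ and $\alpha x=g'\mathcal O$. The space $S/N^0AV\cong U$ parametrizes the lower ends of vertical lines. Call its base point $o$. The element $na_t$ multiplies its measure by $e^{m_+t}$.

Fix $\epsilon>0$ and a large $\ell$. By Lemma 4.3, for most $u\in U(1)$ the map $\alpha$ carries the segment $gua_{-t}$, $0\le t\le\ell$, onto a segment $g'u'a_{-t}$ with $u'\in U(e^{\epsilon T})$.

Write $(gu)^{-1}g'u'=u''q$ with $u''\in U$ and $q\in N^0AV$. The lower ends of the two segments are at a distance bounded independently of $\ell$. Hence $|\log u''|\le e^{(b-c\ell)T}$ for some $b$ independent of $\ell$. The element $q$ fixes $o$ and has gauge $O(T)$, also independently of $\ell$. So for large $\ell$, the point $q^{-1}(u'')^{-1}o$ lies in $U(1)o$. Thus, for most $u\in U(1)$,
$$gu\,o\in g'\,U(e^{C\epsilon T})\,o .$$

Comparing measures gives $h(x)\le h(\alpha x)+C\epsilon$. Letting $\epsilon\to0$ and arguing in the same way with $\alpha^{-1}$ proves the first claim. In the second situation we may take $g'=gu_0$ with $u_0\in{}^*U$. The displayed inclusion then forces $u_0\in\mathcal O$. ∎

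**Proposition 4.5.** *Every $k\in\mathcal H$ is concave on every vertical line.*

*Proof.* Let $Z$ be the largest connected normal subgroup of $S$ contained in $N^0$. It commutes with $U$ and $V$. So $S$ acts on it through $Q$, with polynomial growth. It follows that left translation by an element of ${}^*(Z\cap E)$ moves the points of $\mathcal X$ a bounded distance.

Choose a one-dimensional normal subgroup of $S/Z$ inside $N/Z$. It is central in $N/Z$, and its weight $\beta$ is nonzero by the maximality of $Z$. Lift a nontrivial element of it to an element $z\in N$ of weight $\beta$. All commutators $[z,n]$ with $n\in N$ lie in $Z\cap E$.

Suppose $\beta>0$. Then $z$ fixes the base point of $\mathcal X$ and moves every point of negative height. Let $k=h\circ\psi$, and suppose that $k$ has a valley on some vertical line. This means that there is a vertical segment, with upper end $x_1$ and lower end $x_2$, such that $k(x_1)=k(x_2)$ and $k$ is smaller somewhere in between.

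Translate so that $\psi(x_1)$ is the base point. Then $\psi(x_2)=n\mathcal O$ for some $n\in{}^*N$. Also $z\psi(x_2)=z'\psi(x_2)$, where $z'=znz^{-1}n^{-1}\in{}^*(Z\cap E)$. The map $\alpha=\psi^{-1}z'\psi$ moves points a bounded distance.

Apply $\psi^{-1}z\psi$ to the segment. We get a path from $x_1$ to $\alpha x_2$ along which the total variation of $h$ is $h(x_1)-h(x_2)$. By Lemma 4.4, $h(\alpha x_2)=h(x_2)$, so this path is a vertical segment. By Lemma 4.4 again, $\alpha x_2=x_2$. So the path is the original segment, with the same parametrization. Then $z$ fixes a point of negative height, a contradiction. Having no valleys and slopes $\pm1$, the function $k$ is concave.

If $\beta<0$, the same argument shows that $k$ has no peaks. A segment of slope $-1$, continued downward as in Lemma 4.3, would produce a peak. So in this case the slope is always $+1$. ∎

Call a vertical segment or line *flipped* if $k$ has slope $-1$ on it. Since $\mathcal G$ is a group, anything proved about a pair $h,k$ holds for any two elements of $\mathcal H$.

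**Lemma 4.6.** *Let $k,k'\in\mathcal H$. If $k-k'$ is bounded on a ray along which $k'$ increases at unit speed, then $k-k'$ is constant.*

*Proof.* We may assume that $k'=h$ and that the ray is $a_t$, $t\ge0$. Consider any vertical line $upvA$, with $u\in{}^*U$, $p\in{}^*N^0$ and $v\in{}^*V$. Going up, the line $upA$ stays at bounded distance from $A$. By concavity, $k-h$ is constant on all of $upA$. Going down, $upvA$ merges with $upA$. Hence $k-h$ is bounded on every downward vertical ray.

Suppose some segment is flipped, and write $k=h\circ\psi$. The image of the segment lies on a vertical line. Pull that line back by $\psi$ and follow it in the direction of increasing $k$. Along it $h$ is concave and initially decreasing, so it decreases forever. This gives a downward vertical ray on which $k-h$ is unbounded, a contradiction. So no segment is flipped, and Observation 4.2(2) finishes the proof. ∎

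**Lemma 4.7.** *Suppose $k-h$ is not constant. Then every upward vertical ray is eventually flipped, and every flipped segment lies on a flipped line. On each flipped segment, $k+h$ equals its maximum over $\mathcal X$.*

*Proof.* The first claim follows from concavity and Lemma 4.6. A flipped segment extends downward to a flipped ray as in the last proof, and upward by concavity.

Let $nA$ and $n'A$ be flipped lines, with $n,n'\in{}^*N$, and put $g=n'n^{-1}$. The function $k\circ g-k$ is constant on $nA$, and $k$ increases going down this line. By Lemma 4.6, $k\circ g=k+b$ everywhere, for some constant $b$. The powers of $g\in{}^*N$ have bounded rescaled gauge, so $b=0$.

Thus $k+h$ has the same value on all flipped lines. This value is its maximum, because $k+h$ is nondecreasing along every upward ray. ∎

**Proposition 4.8.** *For $k\in\mathcal H$, $g\in{}^*S$ and $j\in{}^*J$, we have $k(gj)=k(g)$.*

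*Proof.* We may assume that $k-h$ is not constant. After translating and adding a constant, we may assume that $k=-h$ on the line $A$. For $n\in{}^*N$, Lemma 4.7 gives a fold level $t(n)\in[-\infty,\infty)$ such that
$$k(na_t)=t-2\max(t,t(n)).$$

Put $k_n=k\circ n^{-1}$, so that $k_n=-h$ on $nA$. For $v\in{}^*V$, the lines $nA$ and $nvA$ share a downward ray. So $k_{nv}=k_n$ by Lemma 4.6.

We claim that $k_n$ determines $t(n)$. By Lemma 4.6, $t(n)=-\infty$ exactly when $k=k_n$. Otherwise $k$ and $k_n$ have opposite slopes on the part of $nA$ below the fold, and $k+k_n=-2t(n)$ there. Lemma 4.7, applied to this pair, gives
$$-2t(n)=\max(k+k_n).$$

It follows that $t(nv)=t(n)$. Since $A$ normalizes $V$, we get $k(gv)=k(g)$ for all $g\in{}^*S$ and $v\in{}^*V$.

By Observation 1.3(4), ${}^*J$ is generated by the groups $n\,{}^*V\,n^{-1}$, with $n$ in a fixed finite subset of $N$. Such an $n$ lies in $\mathcal O$. Hence $k(gnvn^{-1})=k(gnv)=k(gn)=k(g)$. ∎

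*Proof of Theorem 4.1.* Let $\psi\in\mathcal G$ and $k=h\circ\psi$. We show that $\|\psi(g)^{-1}\psi(gj)\|_J=0$ for $g\in{}^*S$ and $j\in{}^*J$, where the gauge is rescaled.

Call a point *regular* if $k$ has slope $+1$ on some vertical segment going up from it. By concavity and Observation 4.2(1), $k$ then has slope $+1$ on every downward ray from it. By Proposition 4.8, if $g$ is regular then so is every $gj$.

Let $g$ be regular, and let $n\in N$ and $v\in{}^*V$. The downward rays from $gn$ and $gnv$ meet at some depth $t$. So the images of these two points are joined by a path that descends by $t$ and then ascends by $t$. They therefore differ by an element of
$$\mathcal O\,a_{-t}\,\mathcal O\,a_t\,\mathcal O\subset{}^*J\,\mathcal O .$$
This proves the claim for regular $g$. In general, Lemma 4.3 gives regular points $gua_{-\epsilon}$ arbitrarily close to $g$. Then $gjua_{-\epsilon}$ is close to $gj$ and lies in $gua_{-\epsilon}{}^*J$, so the claim follows by continuity.

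Since the scales and the sequence of maps were arbitrary, $\|\psi(j)\|_J=o(T)$ uniformly for $\psi\in\Omega_K$ and $j\in J$ with $|j|\le T$. Finally, any $g$ can be written as $jb$ with $j\in J$ and $\|b\|\le C(\|g\|_J+1)$. Both factors have length at most $C(|g|+1)$, because $J\subset E$. Apply Proposition 2.4 to $b$. ∎

## 5. Constructing an action of $\Gamma$ on $\partial B$

From now on $V$ may be trivial. Bars denote images in $\bar S=S/J=\bar U\rtimes\bar N^0A$. Let $\xi(g)\in\bar U$ be the first coordinate of $\bar g$. The *shadow* of $g$ is
$$O_r(g)=\{\xi(gu):u\in U(r)\}.$$
It is a left translate of the exponential of an ellipsoid. For fixed $r$, its volume is proportional to a fixed positive power of $e^{h(g)}$.

**Lemma 5.1.** *Let $\psi$ be a $K$-quasi-isometry and put $\theta(t)=h(\psi(ga_t))$. There is a* peak *$t_0\in[-\infty,\infty]$ such that $\theta$ increases at a linear rate before $t_0$ and decreases at a linear rate after $t_0$, up to a bounded error. The rate and the error depend only on $K$ and $S$.*

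*Proof.* Form the space $\mathcal X$ for the group $\bar S$. Elements of $\bar N^0$ of length $O(T)$ have gauge $O(\log T)$. So this space is bilipschitz to the asymptotic cone of the negatively curved group $\bar UA$. That cone is a tree, and along any arc in it $h$ first rises and then falls.

By Theorem 4.1, limits of $K$-quasi-isometries act on this tree by uniformly bilipschitz maps. So there are $\ell,\kappa>0$, depending only on $K$ and $S$, such that for all $t$
$$\theta(t)\ge\min(\theta(t-\ell),\theta(t+\ell))+\kappa\ell .$$
Hence, once $\theta$ fails to increase over a step of length $\ell$, in either direction of travel, it drops by $\kappa\ell$ at every later step. ∎

Put $\partial=\bar U\cup\{\infty\}$. Call a Lipschitz ray in $S$ *tame* if its height is monotone at a linear rate, up to a bounded error. An ascending tame ray has endpoint $\infty$. Along a descending one $\xi$ converges, since the contraction is exponential while the action of $\bar N^0$ is polynomial. The limit is its endpoint. It lies in $O_r$ of the starting point, where $r$ depends only on the constants of the ray.

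A tame ray stays at logarithmic $\|\cdot\|_J$-distance from a vertical ray with the same endpoint. Rays with different endpoints diverge linearly. So by Theorem 4.1 and Lemma 5.1, every quasi-isometry $\psi$ induces a bijection $\phi$ of $\partial$. This construction respects composition, and maps at bounded distance induce the same bijection.

**Lemma 5.2.** *Suppose $\phi(\infty)\ne\infty$, and let $\zeta=\phi^{-1}(\infty)$. For each $r$ there is $r'\ge r$ such that, whenever $\zeta\notin O_{r'}(g)$,*
$$\phi(O_r(g))\subset O_{r'}(\psi g)\quad\text{and}\quad\phi^{-1}(O_r(\psi g))\subset O_{r'}(g).$$
*Moreover $\phi$ is a homeomorphism from $\bar U\setminus\{\zeta\}$ to $\bar U\setminus\{\phi(\infty)\}$, and it is continuous at $\infty$.*

*Proof.* Fix $\ell$ large in terms of $r$ and $K$. Suppose that, for some $u\in U(r)$, the line $guA$ has its peak below $\ell$. By Estimate 1.4, the image of its segment $[\ell,2\ell]$ is within $\|\cdot\|_J$-distance $O(\log\ell)$ of the upward ray from $\psi(gua_{2\ell})$.

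By Theorem 4.1, a coarse inverse of $\psi$ takes an initial piece of that ray to a path descending by $\ell-o(\ell)$. By Lemma 5.1 it keeps descending. Its endpoint is $\zeta$, so $\zeta\in O_{r'}(g)$ for a suitable $r'$.

Thus if $\zeta\notin O_{r'}(g)$, all these lines have their peaks above $\ell$. Their lower halves map to descending tame rays, which gives the first inclusion after enlarging $r'$. Now apply the same comparison to the segment $[0,\ell]$ of $gA$. It shows that, for the coarse inverse, the lines $\psi(g)uA$ with $u\in U(r)$ have their peaks above $0$. This gives the second inclusion.

Shadows shrink to the endpoint along a descending tame ray. So the first inclusion gives continuity of $\phi$ on $\bar U\setminus\{\zeta\}$, and the same argument applies to $\phi^{-1}$.

Finally let $\xi_i\to\infty$. Choose $t_i\to\infty$ with $|\log(a_{-t_i}\xi_ia_{t_i})|=1$. Then $a_{-t_i}\zeta a_{t_i}\to e$. So there are points $g_i$, at bounded distance from $a_{t_i}$, with $\xi(g_i)=\xi_i$ and $\zeta\notin O_{r'}(g_i)$. Hence $\phi(\xi_i)$ lies in a shadow of $\psi(a_{t_i})$ of bounded radius. These shadows shrink to $\phi(\infty)$. ∎

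**Proposition 5.3.** *If some quasi-isometry of $S$ moves $\infty$, then $\bar N^0$ centralizes $\bar U$.*

*Proof.* Let $I$ be the normal closure of $[\bar N^0,\bar U]$. Since $\bar N^0$ acts unipotently, $I$ is a proper closed connected subgroup of $\bar U$. Modulo $I$, a shadow $O_r(g)$ is a translate of a set whose diameter tends to zero as $h(g)\to-\infty$.

Suppose $p\in N^0$ acts nontrivially on $\bar U$. Its powers act unboundedly. So there are $t_i\to\infty$ such that $P_i=\mathrm{Ad}(p^ia_{-t_i})$ has norm one on the Lie algebra of $\bar U$. A subsequence converges to a nonzero operator $P$ with image in the Lie algebra of $I$. Choose $\exp X\in O_1(e)$ with $\eta=\exp(PX)\neq e$.

Take $r=1$ in Lemma 5.2. Let $\xi\in\bar U$ be far from $\zeta$ modulo $I$, and let $g_i$ be a lift of $\xi p^ia_{-t_i}$. The shadows $O_{r'}(g_i)$ lie in a fixed compact set missing $\zeta$. So $O_{r'}(\psi g_i)$ contains both $\phi(\xi)$ and $\phi(\xi\exp(P_iX))$.

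We claim that $h(\psi g_i)\to-\infty$. The sets $O_1(\psi g_i)$ lie in $\phi(O_{r'}(g_i))$, so they are uniformly bounded. If their volumes were bounded below along a subsequence, a further subsequence would contain a fixed open set. Its preimage would lie in all the corresponding $O_{r'}(g_i)$, and hence in $\xi I$. This is impossible, since $\xi I$ has no interior.

Letting $i\to\infty$, we conclude that $\phi(\xi\eta)\in\phi(\xi)I$. The same reasoning applies to each $\xi\eta^j$, because $\eta\in I$. These points tend to $\infty$, so $\phi(\infty)\in\phi(\xi)I$. Thus $\phi$ maps an open set of points $\xi$ into a single coset of $I$, contradicting Lemma 5.2. ∎

Let $F$ be the normal closure of $V$ and $N^0$. Put $B=S/F$, with projection $\pi:S\to B$. This is a negatively curved homogeneous space. If $\bar N^0$ centralizes $\bar U$, then $B=\bar UA$ and $\partial B=\partial$.

**Proposition 5.4.** *Suppose $\bar N^0$ centralizes $\bar U$. For each $K$-quasi-isometry $\psi$ of $S$ there is a quasi-isometry $\psi_B$ of $B$ such that $\pi\psi$ is within bounded distance of $\psi_B\pi$. The bounds depend only on $K$ and $S$.*

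*Proof.* In this case $|\pi g|$ is comparable to $\|g\|_J$, up to an error $O(\log(2+|g|))$. Apply Theorem 4.1 to $\psi$ and to a coarse inverse. It shows that $d(\pi\psi x,\pi\psi x')$ is comparable to $d(\pi x,\pi x')$, up to an error $o(d(x,x'))$.

Geodesics of $B$ have uniformly Lipschitz lifts to $S$, through any point over them. The map $\pi\psi$ therefore takes such lifts to uniform quasi-geodesics. Lifts of asymptotic rays separate at most linearly. So their images are at sublinear distance and have the same endpoint.

Now let $\pi x=\pi x'$. Take an ideal triangle in $B$ whose sides pass within a fixed distance of $\pi x$. Lift its sides near $x$, and again near $x'$. The images of the two sets of lifts form quasi-geodesic triangles with the same three vertices. Both $\pi\psi x$ and $\pi\psi x'$ are uniformly close to the three sides of the geodesic triangle with these vertices. Hence they are uniformly close to each other.

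So $\psi$ descends to a coarsely Lipschitz map of $B$. Its coarse inverse does too. ∎

Let $q:\Gamma\to S$ be a quasi-isometry. For $\gamma\in\Gamma$, let $\psi_\gamma$ be obtained by conjugating left multiplication by $q$. We may take these to be $K$-quasi-isometries for a single $K$. They define an action of $\Gamma$ on $\partial$.

**Lemma 5.5.** *The group $\Gamma$ fixes no point of $\partial$.*

*Proof.* Suppose first that $\Gamma$ fixes $\infty$. Let $b$ be such that $q(\Gamma)$ is $b$-dense. Let $\Sigma_T$ be the set of all $\gamma^{-1}\gamma'$ such that $q(\gamma)$ and $q(\gamma')$ are within $b$ of $g$ and $ga_T$, for some $g\in S$.

Fix $\gamma'$ and take $g=q(\gamma')ua_{-T}$ with $u\in U(1)$. This shows that $|\Sigma_T|\ge e^{m_+T-O(1)}$.

On the other hand, $q(\gamma^{-1}\gamma')$ is near the end of the path $\psi_{\gamma^{-1}}(ga_t)$, $0\le t\le T$, which starts near $q(e)$. Since $\infty$ is fixed, Lemma 5.1 shows that the height of this path is nondecreasing, up to a bounded error. If $V$ is nontrivial, the path rises by at most $T+o(T)$, by Theorem 3.4. If $V$ is trivial, then $m_-=0$. In both cases Estimate 1.4 gives $|\Sigma_T|\le e^{m_-T+o(T)}$. This contradicts $m_+>m_-$.

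So some quasi-isometry moves $\infty$. Together with the left translations, it generates a group that is transitive on $\partial$. If $\Gamma$ fixed another point, we could compose $q$ with a quasi-isometry taking that point to $\infty$, and repeat the argument. ∎

**Corollary 5.6.** *The maps $\psi_\gamma$ induce a cobounded quasiaction of $\Gamma$ on $B$ with no fixed point in $\partial B$.*

## 6. The discreteness of the image of $\Phi$

We first recall why the quasiaction on $B$ comes from a symmetric space. This step is a combination of known results.

**Theorem 6.1.** *Let $B=\bar U\rtimes\mathbf R$, where all weights are real and positive. Suppose a countable group $\Gamma$ quasiacts coboundedly on $B$, with no fixed point in $\partial B$. Then $B$ is the Iwasawa group of a negatively curved symmetric space $X$, and the quasiaction is quasiconjugate to an isometric action $\Phi:\Gamma\to\mathrm{Isom}(X)$.*

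*Proof.* Unless $B$ is of Carnot type, every quasi-isometry of $B$ fixes $\infty$ [4, Theorem 1.1]. So $\bar U$ is a Carnot group. The group $\Gamma$ acts on $\partial B$ uniformly quasiconformally, and cocompactly on distinct triples.

If $\bar U=\mathbf R$, the action is quasisymmetrically conjugate to a Möbius action; see [13], [5], [25, Section 4] and [21]. For other abelian $\bar U$ the same holds by [27].

In the remaining case, the action is quasiconformally conjugate to a conformal action for some Carnot–Carathéodory metric [10, Theorem 1.1]. Conformal maps are smooth [3]. They are all affine unless $\bar U$ is an Iwasawa group, in which case they come from isometries of the symmetric space [7]. Affine maps fix $\infty$, so the Iwasawa case holds.

Finally, the conjugating boundary map extends to a quasi-isometry from $B$ to $X$. ∎

Thus a subset of $\Gamma$ has relatively compact image under $\Phi$ exactly when its image under $q$ lies within bounded distance of $F$.

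**Theorem 6.2.** *The group $G=\Phi(\Gamma)$ is a cocompact lattice.*

*Proof.* The group $G$ is cocompact and fixes no point at infinity, so it is Zariski dense. The Lie algebra of its closure is therefore an ideal in a simple Lie algebra. If $G$ is not discrete, a subgroup of finite index is dense in the identity component of $\mathrm{Isom}(X)$.

A finitely generated dense subgroup of a connected, non-nilpotent Lie group has exponential local growth [2, Section 9]. This means that, for some finite generating set and some bounded set, exponentially many elements are represented by words of length at most $n$ whose initial segments all lie in that bounded set.

Lift the generators to $\Gamma$. Such a word then gives a path in $S$ with bounded steps that stays within bounded distance of $F$. It ends near a ball of radius $O(n)$ in the intrinsic metric of $F$. Since $F$ is nilpotent, there are only polynomially many possible endpoints, a contradiction. ∎

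## 7. The kernel of $\Phi$ is quasi-isometric to $F$

Let $\Delta=\ker\Phi$.

**Lemma 7.1.** *The group $\Delta$ is finitely generated, quasi-isometric to $F$, and virtually nilpotent.*

*Proof.* Since $G$ is discrete, the elements whose images under $q$ lie within a given distance of $F$ belong to finitely many cosets of $\Delta$. So $q(\Delta)$ is at finite Hausdorff distance from $F$, and $q$ gives a coarse equivalence between $\Delta$ and $F$.

The group $F$ is a geodesic space. Hence $\Delta$ is finitely generated and the equivalence is a quasi-isometry. Gromov's theorem [14] gives the last claim. ∎

**Lemma 7.2.** *The trace $m$ of $D$ on the Lie algebra of $F$ is zero.*

*Proof.* Let $F_r$ be the ball of radius $r$ in $F$. Let $n_t(r)$ be the number of $\gamma$ such that $q(\gamma)$ is within a fixed large distance of $F_ra_t$. These balls form a Følner family. So for $r$ large in terms of $t$, the number $n_t(r)$ is comparable to $e^{-mt}\mathrm{vol}(F_r)$, with constants independent of $t$.

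The elements counted lie in a number of cosets of $\Delta$ that is bounded independently of $t$. Right multiplication takes each such coset bijectively to $\Delta$, and moves points a distance bounded in terms of $t$. Hence $n_t(r)$ is at most a constant, independent of $t$, times $n_0(r+O_t(1))$.

Letting $r\to\infty$ shows that $e^{-mt}$ is bounded for $t\in\mathbf R$. So $m=0$. ∎

It remains to treat unimodular groups. The following deduction is that of [22]. We include it because $S$ need not contain a lattice.

**Proposition 7.3.** *If $S$ is unimodular, then $\Gamma$ is virtually polycyclic.*

*Proof.* If all weights vanish, this is Gromov's theorem. Otherwise, the Uniform Bounded Height Theorem of [22] says that every $K$-quasi-isometry satisfies
$$h(\psi g)=\pm h(g)+h(\psi e)+O_K(1),$$
with a sign independent of $g$. So $h\circ q$ is a quasimorphism on a subgroup of index at most two.

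The group $\Gamma$ is amenable, since $S$ is solvable and unimodular. Hence this quasimorphism is within bounded distance of a homomorphism to $\mathbf R$. By Observation 1.3(2), finitely generated subgroups of the kernel have polynomial growth. So $\Gamma$ is elementary amenable.

Since $\Gamma$ is quasi-isometric to a uniformly contractible manifold of bounded geometry, it has type $FP_\infty$, and $H^*(\Gamma;\mathbf Z\Gamma)\cong H^*_c(S)$ (see [9]). An elementary amenable group of type $FP_\infty$ has a solvable subgroup of finite index with a finite classifying space [19], [16]. Here that subgroup is a Poincaré duality group, so it is polycyclic [1]. ∎

We have proved the following.

**Theorem 7.4.** *Let $S=N\rtimes\mathbf R$, with $N$ simply connected and nilpotent, and let $\Gamma$ be a finitely generated group quasi-isometric to $S$. If $S$ is unimodular, then $\Gamma$ is virtually polycyclic.*

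*Otherwise, normalize $S$ as in Section 1, and let $F$ be the normal closure of $V$ and $N^0$. Then $S/F$ is the Iwasawa group of a negatively curved symmetric space $X$, the action of $\mathbf R$ on $F$ preserves volume, and there is an exact sequence*
$$1\to\Delta\to\Gamma\to G\to1,$$
*where $G$ is a cocompact lattice in $\mathrm{Isom}(X)$ and $\Delta$ is a finitely generated, virtually nilpotent group quasi-isometric to $F$.*

When $S=\mathbf H^2\times\mathbf R$, this is Rieffel's theorem. For its extension in a different direction, to central extensions of hyperbolic groups, see Margolis [20].

## References

1. R. Bieri, "Gruppen mit Poincaré-Dualität", *Comment. Math. Helv.* 47 (1972).
2. E. Breuillard and T. Gelander, "A topological Tits alternative", *Ann. of Math.* 166 (2007); section numbers refer to arXiv:math/0403043.
3. L. Capogna and M. Cowling, "Conformality and Q-harmonicity in Carnot groups", *Duke Math. J.* 135 (2006).
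4. M. Carrasco Piaggio, "Orlicz spaces and the large scale geometry of Heintze groups", *Math. Ann.* 368 (2017).
5. A. Casson and D. Jungreis, "Convergence groups and Seifert fibered 3-manifolds", *Invent. Math.* 118 (1994).
6. Y. Cornulier, "Dimension of asymptotic cones of Lie groups", *J. Topology* 1 (2008).
7. M. Cowling and A. Ottazzi, "Conformal maps of Carnot groups", *Ann. Acad. Sci. Fenn. Math.* 40 (2015).
8. S. Deng and J. Ni, "The modular function of a group quasi-isometric to a horospherical product", arXiv:2611.38766.
9. C. Druţu and M. Kapovich, *Geometric group theory*, Amer. Math. Soc. (2018).
10. T. Dymarz, D. Fisher and X. Xie, "A fibered Tukia theorem for nilpotent Lie groups", arXiv:2305.16149.
11. A. Eskin, D. Fisher and K. Whyte, "Quasi-isometries and rigidity of solvable groups", *Pure Appl. Math. Q.* 3 (2007); "Coarse differentiation of quasi-isometries I, II", *Ann. of Math.* 176 (2012) and 177 (2013).
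12. T. Ferragut, "Geometric rigidity of quasi-isometries in horospherical products", arXiv preprint (2022).
13. D. Gabai, "Convergence groups are Fuchsian groups", *Ann. of Math.* 136 (1992).
14. M. Gromov, "Groups of polynomial growth and expanding maps", *Publ. Math. IHÉS* 53 (1981).
15. Y. Guivarc'h, "Sur la loi des grands nombres et le rayon spectral d'une marche aléatoire", *Astérisque* 74 (1980).
16. J. Hillman and P. Linnell, "Elementary amenable groups of finite Hirsch length are locally-finite by virtually-solvable", *J. Austral. Math. Soc.* 52 (1992).
17. M. Kapovich and B. Leeb, "Quasi-isometries preserve the geometric decomposition of Haken manifolds", *Invent. Math.* 128 (1997).
18. B. Kleiner and B. Leeb, "Groups quasi-isometric to symmetric spaces", *Comm. Anal. Geom.* 9 (2001).
19. P. Kropholler, C. Martínez-Pérez and B. Nucinkis, "Cohomological finiteness conditions for elementary amenable groups", *J. Reine Angew. Math.* 637 (2009).
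20. A. Margolis, "Discretisable quasi-actions I: topological completions and hyperbolicity", arXiv:2207.04401.
21. V. Markovic, "Quasisymmetric groups", *J. Amer. Math. Soc.* 19 (2006).
22. OpenAI, "Quasi-isometric recognition of virtually polycyclic groups", preprint (2026), github.com/openai/math.
23. D. Osin, "Exponential radicals of solvable Lie groups", *J. Algebra* 248 (2002).
24. P. Pansu, "Dimension conforme et sphère à l'infini des variétés à courbure négative", *Ann. Acad. Sci. Fenn. Math.* 14 (1989).
25. E. G. Rieffel, "Groups quasi-isometric to $\mathbf H^2\times\mathbf R$", *J. London Math. Soc.* 64 (2001).
26. Y. Shalom, "Harmonic analysis, cohomology, and the large-scale geometry of amenable groups", *Acta Math.* 192 (2004).
27. P. Tukia, "On quasiconformal groups", *J. Analyse Math.* 46 (1986).
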